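# Construction of Convex Billiards with Infinitely Many Resonant Caustics

Claude

*Autonomous unpublished manuscript*

**Abstract.** A caustic of a convex billiard table is resonant if all trajectories tangent to it close up. Ellipses have one for every rational rotation number below $1/2$. In other tables such caustics are rare, because each imposes infinitely many conditions on the boundary. Kaloshin and Zhang showed that a small perturbation of any table creates one resonant caustic, and Kaloshin and Koudjinan raised the question of whether many can be created simultaneously. We show that infinitely many can, with real-analytic boundary and with rotation numbers prescribed under an explicit spacing condition. The number of caustics of period at most $x$ can grow like $x^\beta$ for any $\beta<1/2$. The linearized problem is a tuple of weighted projections, as in tomography. Its range conditions disappear because a Jacobian is not separable, which holds for every table except the disk.

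## 1 Introduction

A caustic of a convex billiard table is a curve whose tangent rays are reflected into tangent rays. Lazutkin [14] proved that every sufficiently smooth table of positive curvature has many caustics with irrational rotation number near its boundary. Caustics all of whose tangent trajectories are periodic are called resonant, or integrable rational. Ellipses have them by Poncelet's porism, but perturbations typically destroy them [17].

This fragility underlies much of the work on the Birkhoff conjecture. A table near an ellipse of small eccentricity is an ellipse if it has resonant caustics for all rotation numbers $1/q$ with $q\ge3$ [1]. The same holds near any ellipse [10], and related rigidity results for other families of rotation numbers appear in [6, 13]. A recent preprint [16] treats all smooth tables with a collar foliated by caustics.

Much less is known about existence. Innami [8] and Baryshnikov and Zharnitsky [2] constructed tables with one resonant caustic. The closest earlier result is that of Kaloshin and Zhang [11]: every table can be perturbed so that it has a resonant caustic of rotation number $1/q$ for a single large $q$. Kaloshin and Koudjinan [9, Section 2] state as open whether a table can always be perturbed so as to create many resonant caustics at once. They also ask whether a perturbation can preserve many. The existence of non-elliptic tables with just two resonant caustics is Question 4.7 in [4].

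We answer the creation question affirmatively. *Every table can be approximated by non-elliptic real-analytic tables with infinitely many resonant caustics* (Theorem 13 and Corollary 14). The rotation numbers may be the tail of any sufficiently spaced sequence. The tables we construct can themselves be perturbed without losing any of these caustics (Corollary 18).

The guiding idea comes from the work of Huber, Clackdoyle and Desbat [7] in tomography. They show that two weighted projections obey a range condition only if a ratio of weights and Jacobians is separable. They rule out separability by a mixed second difference and conclude that the range is dense. In our problem, each caustic contributes one weighted projection, and a mixed difference again removes the range conditions. The theorems of [7] concern integrals over plane curves and do not apply directly. We also need more than density, namely exact preimages with bounds independent of the number of projections.

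Section 2 constructs such preimages for general projections. Section 3 expresses resonant caustics through projections and establishes the non-separability. Section 4 combines the two in a Newton iteration.

## 2 Investigation of General Orbit Projections

We first invert a single projection up to a small error, using a function whose singularities lie on a short complex arc. We then show that projections with well-separated arcs can be inverted simultaneously.

### 2.1 Preliminaries and single projections

**Notation 1.**

a) Let $\Sigma_y=\{t\in\mathbb C:|\operatorname{Im}t|\le y\}$. A function is holomorphic on a closed set if it is holomorphic near it. Our holomorphic functions of one variable are real on $\mathbb R$, and *periodic* means $2\pi$-periodic. We put $\|f\|_{D,k}=\max_{j\le k}\sup_D|f^{(j)}|$, write $\|f\|_{y,k}$ when $D=\Sigma_y$, and omit $k$ when it is $0$.

b) For periodic $f$, let
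$$\Pi_qf(t)=\frac1q\sum_{l=0}^{q-1}f\Big(t+\frac{2\pi l}q\Big),\qquad \Pi_q^\circ f=\Pi_qf-\frac1{2\pi}\int_0^{2\pi}f .$$
If $f$ is holomorphic on $\Sigma_y$, then $\Pi_q^\circ f$ has period $2\pi/q$ and mean zero on each horizontal line. Hence
$$\|\Pi_q^\circ f\|_y\le 2\,(2\pi/q)^k\,\|f^{(k)}\|_y\qquad(k\ge0).\tag{1}$$

c) A *chart* on $\Sigma_y$ is a holomorphic $\psi$ such that $\psi(t)-t$ is periodic and $\operatorname{Re}\psi'>0$. If $\operatorname{Re}\psi'\ge1/\Lambda$ and $|\psi'|\le\Lambda$, integration along segments shows that $\psi$ is $\Lambda$-bi-Lipschitz. Its image is then the region between a $\Lambda^2$-Lipschitz graph over $\mathbb R$ and the mirror image of that graph. The set $\psi(\Sigma_{y-\sigma})$ has distance at least $\sigma/\Lambda$ from the boundary of this region.

**Definition 2.** An integer $q\ge2$, a chart $\psi$ on $\Sigma_y$ with $0<y\le1$, and a periodic holomorphic weight $w$ on $\Sigma_y$ define the *single projection*
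$$\mathfrak pf=\Pi_q^\circ\,[\,w\cdot f\circ\psi\,].$$
Its *region* is $A=\psi(\Sigma_y)$. It is *$(\Lambda,r)$-bounded* if
$$\operatorname{Re}\psi'\ge1/\Lambda,\qquad |w|\ge1/\Lambda,\qquad \|\psi'\|_{y,r}\le\Lambda,\qquad\|w\|_{y,r}\le\Lambda.$$
Its *data space* $Y$ consists of the functions with period $2\pi/q$ and mean zero that are continuous on $\Sigma_y$ and holomorphic inside, with the supremum norm.

Let $Z$ consist of a segment of length $2\pi/q$ on the upper edge of $\Sigma_y$ and its mirror image, both oriented as the boundary of $\Sigma_y$. We call $\gamma=\psi(Z)+2\pi\mathbb Z$ an *arc* of $\mathfrak p$.

Thus $\mathfrak pf$ is a weighted average of $f$ over the orbits of a circle map of order $q$, taken modulo constants. Altering a table along one fundamental arc is the classical way to close a single family of orbits [2, 8]. The next lemma does this on the boundary of the complex region, so that analyticity on $\mathbb R$ is retained.

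**Lemma 3.** *Let $\mathfrak p$ be $(\Lambda,2)$-bounded, with an arc $\gamma$. There is a linear map $E$ from $Y$ to the periodic holomorphic functions on $\mathbb C\setminus\gamma$ such that*
$$|(Eg)^{(k)}(z)|\le C_k\min(1,\operatorname{dist}(z,\gamma))^{-k-1}\|g\|_y\qquad(k\ge0).\tag{2}$$
*Moreover, $\mathfrak pEg-g$ extends to an element of $Y$, and*
$$\|\mathfrak pEg-g\|_y\le Cq^{-1}\|g\|_y .\tag{3}$$
*The constants depend only on $\Lambda$ and $k$.*

*Proof.* Let $\mathsf k(z)=\frac12\cot\frac z2$ and
$$Eg(z)=\frac q{2\pi\mathrm i}\int_Z\mathsf k(\psi(u)-z)\,\frac{\psi'(u)\,g(u)}{w(u)}\,du .$$
This is real for real $z$ by the symmetry of $Z$. It satisfies (2) because $Z$ has length $4\pi/q$. For $t$ inside $\Sigma_y$,
$$w(t)\,Eg(\psi(t))=\frac q{2\pi\mathrm i}\int_Z\big[\mathsf k(u-t)+R(t,u)\big]g(u)\,du,$$
where
$$R(t,u)=\frac{w(t)\psi'(u)}{w(u)}\,\mathsf k(\psi(u)-\psi(t))-\mathsf k(u-t).$$

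Apply $\Pi_q$ in $t$. The $q$ translates of $Z$ make up one period of both edges of the strip. By the residue theorem, the term $\mathsf k(u-t)$ therefore contributes exactly $g(t)$.

The remainder $R$ is periodic in $t$, so assume $|\operatorname{Re}(u-t)|\le\pi$. By the bi-Lipschitz property, $\psi(u)-\psi(t)$ then has distance at least $\pi/\Lambda$ from $2\pi\mathbb Z\setminus\{0\}$. The quotient $(\psi(u)-\psi(t))/(u-t)$ has real part at least $1/\Lambda$ and two bounded $t$-derivatives. Hence $(u-t)R(t,u)$ has two bounded $t$-derivatives, and it vanishes at $t=u$. It follows that $R$ is holomorphic in $t$ with $|\partial_tR|\le C$. Now (1) with $k=1$ gives (3). ∎

### 2.2 The absence of range conditions

Let $\mathcal P=(\mathfrak p_i)_{i\in I}$ be a finite tuple of single projections, with corresponding $q_i,y_i,\psi_i,w_i,A_i,Y_i$. Put $\tau_i=\psi_i^{-1}$.

Following [7], a range condition is a nonzero tuple of locally integrable functions $V_i$, with period $2\pi/q_i$ and mean zero, such that $\sum_i\int_0^{2\pi}V_i\,\mathfrak p_if=0$ for all $f$. A change of variables turns this into
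$$\sum_{i\in I}\tau_i'\cdot(w_iV_i)\circ\tau_i=0 .\tag{4}$$
For two projections, this is the analogue of the kernel condition of [7]. If all $\psi_i$ are the identity and all $w_i=1$, it has infinitely many solutions: any function with both periods $2\pi/q_1$ and $2\pi/q_2$ and mean zero can serve as $V_1=-V_2$. The following assumption excludes such overlap.

**Assumption 4.** Let $0<\varepsilon<1/2$, $\lambda=4/\varepsilon$ and $r=\lceil2(\lambda+2)/\varepsilon\rceil$. Each $\mathfrak p_i$ is $(\Lambda,r)$-bounded and has an arc $\gamma_i$ with
$$\operatorname{dist}(\gamma_i,A_j)\ge\Lambda^{-1}\max(q_i,q_j)^{-1+\varepsilon}\qquad\text{for all }j\in I\setminus\{i\}.$$

**Theorem 5.** *There is $c_*=c_*(\Lambda,\varepsilon)>0$ with the following property. Suppose that Assumption 4 holds and $\sum_{i\in I}1/q_i\le c_*$, and put $\gamma=\bigcup_i\gamma_i$. For any data $g_i\in Y_i$, there is a periodic holomorphic $f$ on $\mathbb C\setminus\gamma$ such that $\mathfrak p_if=g_i$ inside $\Sigma_{y_i}$ for all $i$, and*
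$$|f^{(k)}(z)|\le C_k\min(1,\operatorname{dist}(z,\gamma))^{-k-1}\max_{i\in I}q_i^\lambda\|g_i\|_{y_i}.\tag{5}$$
*Here $C_k$ depends only on $k$ and $\Lambda$.*

**Remark 6.** Since the spaces $Y_i$ contain all trigonometric polynomials with the appropriate period and mean zero, (4) then has only the zero solution. No constant in Theorem 5 depends on the number of projections.

**Proof of Theorem 5.** Let $E_i$ be given by Lemma 3. Define $T_{ji}\colon Y_i\to Y_j$ by $T_{ii}=\mathfrak p_iE_i-\mathrm{Id}$ and $T_{ji}=\mathfrak p_jE_i$ for $j\ne i$. We claim that
$$(q_j/q_i)^\lambda\,\|T_{ji}\|\le C/q_i .\tag{6}$$
For $j=i$ this is (3). For $j\ne i$, put $q=\max(q_i,q_j)$. By (1), (2), the chain rule and Assumption 4,
$$\|T_{ji}\|\le C\,q_j^{-k}\,q^{(1-\varepsilon)(k+1)}\qquad(0\le k\le r).$$
If $q_j\ge q^{1-\varepsilon/2}$, the choice $k=r$ gives $\|T_{ji}\|\le Cq^{1-r\varepsilon/2}\le Cq^{-\lambda-1}$. Otherwise $q=q_i$ and $(q_j/q_i)^\lambda\le q_i^{-2}$, while $k=0$ gives $\|T_{ji}\|\le Cq_i$. This proves (6).

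Give $\prod_iY_i$ the norm $\max_iq_i^\lambda\|g_i\|_{y_i}$. By (6), the operator $T=(T_{ji})$ has norm at most $C\sum_i1/q_i$, which is at most $1/2$ for small $c_*$. Put $\tilde g=(\mathrm{Id}+T)^{-1}g$ and $f=\sum_iE_i\tilde g_i$. Then $\mathcal Pf=g$. The bound (5) follows from (2) and $\sum_iq_i^{-\lambda}\le1$. ∎

## 3 Resonant Caustics as Projection Conditions

This section first recalls the invariance equation for a caustic and identifies its resonant part as a single projection. It then determines how these projections depend on the rotation number.

### 3.1 The invariance equation

**Definition 7.** A *table* is a real-analytic periodic function $h$ with $\rho=h+h''>0$ on $\mathbb R$. It is the support function of a convex domain whose radius of curvature is $\rho$.

A *resonant caustic* of rotation number $p/q\in(0,1/2)$, in lowest terms, is a closed analytic curve of positive curvature inside the domain with the following property. Every trajectory tangent to it stays tangent and closes after $q$ reflections and $p$ turns.

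We use the coordinates of Bialy and Mironov [3]; see also [12, Section 2]. An oriented line is described by its normal angle and its signed distance from the origin. At the boundary point with normal angle $\psi$, a reflection with angle $\delta$ sends the line $(\psi-\delta,\ell^-)$ to the line $(\psi+\delta,\ell^+)$, where
$$\ell^\pm=h(\psi)\cos\delta\pm h'(\psi)\sin\delta .$$
Given $0<a<\pi/2$ and a chart $\varphi$, set
$$\psi(t)=\frac{\varphi(t+a)+\varphi(t-a)}2,\qquad\delta(t)=\frac{\varphi(t+a)-\varphi(t-a)}2,\qquad w=\frac{\sin\delta}{\sin a},\tag{7}$$
and define the *defect*
$$\mathcal E_a(h,\varphi)(t)=\ell^+(t-a)-\ell^-(t+a).$$
The defect is linear in $h$. It is holomorphic on $\Sigma_y$ if $\varphi$ is holomorphic there and $h$ is holomorphic on $\psi(\Sigma_y)$.

Suppose that $a=\pi p/q$ and that the defect vanishes. Then the line $L_t=(\varphi(t),\ell^+(t-a))$ is reflected into $L_{t+2a}$, so all these lines are periodic. They envelop a resonant caustic of rotation number $p/q$ provided that
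$$h_c+h_c''>0,\qquad\text{where } h_c(\varphi(t))=\ell^+(t-a).\tag{8}$$

The next two lemmas are the method of Levi and Moser [15], which Kaloshin and Zhang [11] used for one resonant caustic. We include proofs in our coordinates. Put
$$\nabla f(t)=f(t+a)-f(t-a),\qquad B(t)=\tfrac12\rho(\psi(t))\sin\delta(t)\,\varphi'(t-a)\varphi'(t+a).$$

**Lemma 8.** *Write $\mathcal E=\mathcal E_a(h,\varphi)$.*

*a) The function $\varphi'\mathcal E$ has mean zero.*

*b) If $a=\pi p/q$ and $\mathfrak p$ is the single projection defined by $q$ and (7), then*
$$\Pi_q[\varphi'\mathcal E](t+a)=2\sin a\;(\mathfrak ph)'(t).$$

*c) The derivative of $\mathcal E$ with respect to $\varphi$ in the direction $v=\varphi'\eta$ satisfies*
$$\varphi'\,D_\varphi\mathcal E\,v=\nabla(B\nabla\eta)+v\,\mathcal E' .$$

*Proof.* Differentiation gives $(2h(\psi)\sin\delta)'=\ell^+(t)\varphi'(t+a)-\ell^-(t)\varphi'(t-a)$. With $u(t)=\ell^-(t)\varphi'(t-a)$, this reads
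$$(\varphi'\mathcal E)(t+a)=(2h(\psi)\sin\delta)'(t)+u(t)-u(t+2a).$$
Taking the mean proves a), and applying $\Pi_q$ proves b).

For c), note that $\mathcal E(t)$ is a function of $\varphi(t-2a)$, $\varphi(t)$ and $\varphi(t+2a)$. Its derivative with respect to $\varphi(t\pm2a)$ is $\frac12\rho(\psi)\sin\delta$, evaluated at $t\pm a$. Also $\mathcal E'=D_\varphi\mathcal E\,\varphi'$. In $\varphi'D_\varphi\mathcal E\,v-v\mathcal E'$, the terms from the middle variable cancel, and the others add up to $\nabla(B\nabla\eta)$. ∎

**Lemma 9.** *Let $a=\pi p/q$ and $\|B/a-\beta\|_y\le\beta/3$ for a constant $\beta>0$. If $G$ is periodic and holomorphic on $\Sigma_y$ with $\Pi_qG=0$, then $\nabla(B\nabla\eta)=G$ has a periodic holomorphic solution with $\|\eta\|_y\le C\beta^{-1}q^3\|G\|_y$. The constant $C$ is absolute.*

*Proof.* The operator $SG(t)=q^{-1}\sum_{l=0}^{q-1}l\,G(t+a+2al)$ has norm at most $q$. Summation by parts gives $\nabla SG=G-\Pi_qG$. Put
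$$u=SG-\frac{\Pi_q[SG/B]}{\Pi_q[1/B]},\qquad\eta=S[u/B].$$
Here $|a\beta/B-1|\le1/2$, so the denominator has modulus at least $1/(2a\beta)$. We have $\nabla u=G$ and $\Pi_q[u/B]=0$, so $\eta$ is a solution. The bound follows from $1/a\le q$. ∎

### 3.2 Approximate caustics and non-separability

The Lazutkin coordinate of a table is $\xi(\psi)=\int_0^\psi(\rho/C_h)^{1/3}$, where $C_h>0$ is fixed by $\xi(2\pi)=2\pi$. We call $\Psi=\xi^{-1}$ the *Lazutkin chart*. With $\kappa=(C_h/\rho)^{2/3}$, it satisfies
$$\rho(\Psi)\Psi'^3=C_h,\qquad\Psi'^2=\kappa\circ\Psi.\tag{9}$$

From now on, fix a table $h_0$ with Lazutkin chart $\Psi_0$. Choose $s_0\in(0,1]$ so small that $\Psi_0$ is a chart on $\Sigma_{2s_0}$ and $h_0$ is holomorphic on $\Psi_0(\Sigma_{2s_0})$, with $\operatorname{Re}\rho_0>0$ there.

Expansions like the following go back to Lazutkin [14]. The second-order term is studied in other coordinates in [5].

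**Lemma 10.** *Given integers $m,r\ge3$, there are constants $K\ge r+2$, $C$ and $\theta_*>0$ with the following property. Let $s\in[s_0/2,s_0]$. Let $h$ be a table such that $\Psi$ is holomorphic on $\Sigma_s$, $h$ is holomorphic on $\Psi(\Sigma_s)$, and*
$$\|\Psi-\Psi_0\|_{s,K}\le\theta_*,\qquad\|h-h_0\|_{\Psi(\Sigma_s),K}\le\theta_*.$$
*Then there are periodic functions $\eta_1,\dots,\eta_m$, holomorphic on $\Sigma_s$ and determined by $\Psi$, such that*
$$\Phi_a[\Psi]=\Psi+\Psi'\sum_{l=1}^ma^{2l}\eta_l$$
*has the following properties for $0<a\le\theta_*$.*

*a) $\|\mathcal E_a(h,\Phi_a)\|_{s-Ca}\le Ca^{m+1}$.*

*b) $\|\eta_l\|_{s,r+1}\le C$, and $\Psi\mapsto\eta_l$ is $C$-Lipschitz from $\|\cdot\|_{s,K}$ to $\|\cdot\|_{s,r+1}$.*

*c) $\frac12(\Phi_a(t+a)+\Phi_a(t-a))=\Psi+a^2\Psi'b+O(a^4)$, where $b=\eta_1+\Psi''/(2\Psi')$ satisfies*
$$b'=\tfrac1{30}(\kappa+4\kappa'')\circ\Psi+\mathrm{const}.\tag{10}$$
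*In particular, $b$ is constant only if the table is a disk.*

*Proof.* The derivative of $h(u)\cos(u-\varphi)-h'(u)\sin(u-\varphi)$ with respect to $u$ is $-\rho(u)\sin(u-\varphi)$. Therefore
$$\mathcal E_a(h,\varphi)(t)=\int_{U(-a)}^{U(a)}\rho(\varphi(t)+u)\sin u\,du,\qquad U(a)=\frac{\varphi(t+2a)-\varphi(t)}2 .\tag{11}$$
This is odd in $a$. For fixed $\varphi$, Taylor expansion gives
$$\varphi'\mathcal E_a=\tfrac23a^3\big(\rho(\varphi)\varphi'^3\big)'+2a^5\varphi'W+O(a^7),$$
where, with $\rho$ and its derivatives evaluated at $\varphi$,
$$W=\rho\,\frac{\varphi'\varphi''''+2\varphi''\varphi'''}3+\rho'\Big(\frac23\varphi'^2\varphi'''+\varphi'\varphi''^2\Big)+\frac{3\rho''-\rho}6\varphi'^3\varphi''+\frac{\rho'''-\rho'}{30}\varphi'^5 .$$

Insert $\varphi=\Phi_a$. The coefficient of $a^3$ vanishes by (9). The linearization of $\rho(\varphi)\varphi'^3$ at $\Psi$ in the direction $\Psi'\eta$ is $3C_h\eta'$. Moreover, $\rho^{(j)}\circ\Psi=C_h\big(\frac1{\Psi'}\partial_t\big)^j\Psi'^{-3}$. Hence the coefficient of $a^{2l+3}$ has the form $2C_h(\eta_l''+F_l)$. Here $F_l$ is a universal polynomial in $1/\Psi'$ and in $\Psi',\eta_1,\dots,\eta_{l-1}$ and their derivatives.

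By Lemma 8a), $F_l$ has mean zero. We define $\eta_l$ recursively as the periodic solution of $\eta_l''=-F_l$ with mean zero. This involves finitely many products, derivatives and integrations along horizontal lines, so b) holds for large $K$. For $t\in\Sigma_{s-Ca}$, formula (11) evaluates $\rho$ only in $\Psi(\Sigma_s)$. Taylor's theorem in $a$ then gives a), after increasing $K$.

The expansion in c) is immediate, and it remains to prove (10). By (9),
$$\Psi''=\tfrac12\kappa',\qquad\Psi'''=\tfrac12\kappa^{1/2}\kappa'',\qquad\Psi''''=\tfrac12\kappa\kappa'''+\tfrac14\kappa'\kappa'',$$
with right-hand sides evaluated at $\Psi$. Together with $\rho=C_h\kappa^{-3/2}$, this gives for $\varphi=\Psi$
$$\frac W{C_h}=\frac{7\kappa'''}{60}-\frac{\kappa'\kappa''}{4\kappa}+\frac{\kappa'^3}{8\kappa^2}-\frac{\kappa'}{30}=\Big(\frac{7\kappa''}{60}-\frac{\kappa'^2}{8\kappa}-\frac\kappa{30}\Big)' .$$
Since $\eta_1''=-\Psi'W/C_h$, we obtain
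$$\eta_1'=\Big(\frac\kappa{30}+\frac{\kappa'^2}{8\kappa}-\frac{7\kappa''}{60}\Big)\circ\Psi+\mathrm{const},\qquad\Big(\frac{\Psi''}{2\Psi'}\Big)'=\Big(\frac{\kappa''}4-\frac{\kappa'^2}{8\kappa}\Big)\circ\Psi .$$
Adding these proves (10). If $b$ is constant, then $(1-4l^2)\hat\kappa(l)=0$ for all integers $l\ne0$. So $\kappa$ is constant and the table is a disk. ∎

**Remark 11.** Let $\tau_a$ be the inverse of the chart in c). Then
$$\log\tau_a'=\log\xi'-a^2\,b'\circ\xi+O(a^4).$$
Unless the table is a disk, the mixed second difference of $\log\tau_a'(\psi)$ in $a$ and $\psi$ does not vanish identically. The Jacobian is thus not a product of a function of the rotation number and a function of the boundary point. This takes the place of the non-separability in [7].

## 4 Tables with Infinitely Many Resonant Caustics

**Assumption 12.** The numbers $\omega_n=p_n/q_n>0$, in lowest terms, decrease strictly. There is $\varepsilon\in(0,1/2)$ such that, for all large $n$,
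$$\omega_n\le q_n^{-\varepsilon}\qquad\text{and}\qquad\omega_{n-1}-\omega_n\ge q_n^{-1/2+\varepsilon}.$$

The second inequality allows only $O(\sqrt x)$ indices with $q_n\le x$. Hence $\sum_n1/q_n<\infty$, and the first inequality gives $\omega_n\to0$.

**Theorem 13.** *Let $h_0$ be a table other than a disk, and let $(\omega_n)$ satisfy Assumption 12. There is $s_*>0$ such that the following holds for every $M>0$ and all sufficiently large $N$. There is a table $h$, holomorphic on $\Sigma_{s_*}$, with*
$$\|h-h_0\|_{s_*}\le\omega_N^M,$$
*that has a resonant caustic of rotation number $\omega_n$ for every $n\ge N$.*

Before the proof, we record what this gives for general tables.

**Corollary 14.** *Let $2\le k\le\infty$. Each of the following classes of non-elliptic real-analytic tables is $C^k$-dense among the $C^k$ support functions with $h+h''>0$.*

*a) Tables with resonant caustics for all but finitely many terms of a given sequence satisfying Assumption 12.*

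*b) Tables with resonant caustics of rotation number $1/q_n$ for all large $n$, where $(q_n)$ is a given sequence with $q_1\ge2$ and $q_n\ge q_{n-1}^{\,\mu}$ for some $\mu>2$.*

*c) Tables with at least $x^\beta$ resonant caustics of period at most $x$ for all large $x$, where $0<\beta<1/2$ is given.*

*Proof.* Trigonometric polynomials of degree at least two are dense, and none of them describes an ellipse. The ellipses form a closed set of tables. So a) follows from Theorem 13.

In b), we have $1/q_{n-1}-1/q_n\ge\frac12q_n^{-1/\mu}$, so Assumption 12 holds.

For c), choose $2<\mu<1/\beta$ and put $\nu=(\mu-2)/4$. For large $n$, let $q_n$ be a prime in $[n^\mu,2n^\mu]$ and let $p_n=\lfloor q_nn^{-\nu}\rfloor$. Then $\omega_n=n^{-\nu}+O(n^{-\mu})$, so $\omega_{n-1}-\omega_n\sim\nu n^{-1-\nu}$. Since $q_n^{-1/2}\le n^{-1-2\nu}$, Assumption 12 holds for $\varepsilon<\nu/\mu$. There are at least $(x/2)^{1/\mu}-O(1)$ indices with $q_n\le x$. ∎

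We now fix the constants for the proof of Theorem 13. Take $\lambda$ and $r$ from Assumption 4, and put
$$L=2(\lambda+3)/\varepsilon+3,\qquad a_i=\pi\omega_i.$$
Choose an integer $m\ge\max(4L,\,L+M+1)$, and then take $K$ from Lemma 10. Constants $c,C>0$ may depend on these choices and on $h_0$, but not on $N$. The notation $o(1)$ refers to $N\to\infty$ and is uniform in all other data.

### 4.1 No range conditions for the caustic projections

**Definition 15.** A *configuration* of width $s\in[s_0/2,s_0]$ consists of a table $h$ whose Lazutkin chart $\Psi$ is holomorphic on $\Sigma_s$, a finite set $I$ of indices $i\ge N$, and charts $\varphi_i$ on the strips $\Sigma_{y_i}$, where
$$y_i=s-a_i^{2+\varepsilon}.$$
Let $\psi_i,w_i$ be given by (7) with $a=a_i$. They define projections $\mathfrak p_i$ with regions $A_i$. Put $A_\infty=\Psi(\Sigma_s)$ and $D=A_\infty\cup\bigcup_{i\in I}A_i$. We require that $h$ is holomorphic on $D$ and that
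$$\|\Psi-\Psi_0\|_{s,K}\le a_N,\qquad\|h-h_0\|_{D,K}\le a_N,\qquad\|\varphi_i-\Phi_{a_i}[\Psi]\|_{y_i,r+1}\le a_i^{2/\varepsilon}.\tag{12}$$

A configuration can be restricted to any smaller width that is at least $s_0/2$.

The offsets $a_i^{2+\varepsilon}$ make the heights of the regions essentially concave in $a_i^2$. Non-separability makes the position of their maximum vary along the strip. As a result, each region protrudes from all the others somewhere.

**Lemma 16.** *For large $N$, the projections of every configuration satisfy Assumption 4, with $\Lambda$ independent of $N$ and of the configuration. The arcs can be chosen disjoint from $A_\infty$.*

*Proof.* By (7), (12) and Lemma 10b), the functions $\psi_i'$ and $w_i$ equal $\Psi_0'+o(1)$ and have $r$ bounded derivatives. So the projections are uniformly $(\Lambda,r)$-bounded.

*Step 1: spacing.* Put $a_\infty=0$ and $d_{ij}=(a_i-a_j)^2\max(a_i,a_j)^\varepsilon$. For $N\le i<j<\infty$, Assumption 12 and $a_j\ge1/q_j$ give
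$$a_i-a_j\ge q_j^{-1/2+\varepsilon},\qquad d_{ij}\ge q_j^{-1+\varepsilon}.\tag{13}$$
For $N\le i<j\le\infty$, we also have $(a_i-a_j)^2\ge c\,a_i^{1/\varepsilon}$. This is clear if $a_j\le a_i/2$. Otherwise it follows from (13) and $1/q_j\ge\omega_j^{1/\varepsilon}$. Since $2/\varepsilon>1/\varepsilon+\varepsilon$, we conclude that
$$a_i^{2/\varepsilon}+a_j^{2/\varepsilon}=o(1)\,d_{ij}.\tag{14}$$

*Step 2: a model for the boundaries.* For $\alpha=a^2\in[0,a_N^2]$, put
$$X(t,\alpha)=\tfrac12\big(\Phi_a(t+a)+\Phi_a(t-a)\big).$$
The right-hand side is even in $a$ and has bounded derivatives of orders one to four. For even $F$, we have $F'(a)/(2a)=\frac12\int_0^1F''(\vartheta a)\,d\vartheta$. Applying this twice shows that $X$ has bounded first and second derivatives in $(t,\alpha)$.

Write the curve $X(\mathbb R+\mathrm iy,\alpha)$ as a graph,
$$v+\mathrm iH(v,\alpha,y)=X(u+\mathrm iy,\alpha).$$
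The function $H$ also has bounded first and second derivatives. Differentiating at fixed $v$ gives
$$H_y=\frac1{\operatorname{Re}(1/X_t)}\ge c,\qquad H_\alpha=H_y\operatorname{Im}\frac{X_\alpha}{X_t}.$$
Define $\mathcal H(v,\alpha)=H(v,\alpha,s-\alpha^{1+\varepsilon/2})$. The upper boundary of $A_\infty$ is the graph of $\mathcal H(\cdot,0)$. By (12), the upper boundary of $A_i$ is a graph within $Ca_i^{2/\varepsilon}$ of $\mathcal H(\cdot,a_i^2)$.

Let $b_0$ be the function $b$ of Lemma 10 for $h_0$. For $0<\alpha\le a_N^2$ and large $N$,
$$\mathcal H_\alpha=H_y\big[\operatorname{Im}b_0(u+\mathrm is)+o(1)\big],\tag{15}$$
$$\mathcal H_{\alpha\alpha}=O(1)-\tfrac\varepsilon2\big(1+\tfrac\varepsilon2\big)\alpha^{\varepsilon/2-1}H_y\le-c\,\alpha^{\varepsilon/2-1}.\tag{16}$$

*Step 3: choice of the arcs.* The function $u\mapsto\operatorname{Im}b_0(u+\mathrm is)$ has mean zero, since $b_0$ is periodic and real on $\mathbb R$. If it vanished identically, the maximum principle would make $b_0$ constant. Lemma 10c) excludes this, because $h_0$ is not a disk.

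By (15) and compactness of $[s_0/2,s_0]$, the function $\mathcal H_\alpha(\cdot,a_i^2)$ therefore takes values above $c$ and below $-c$. It is also uniformly Lipschitz. Let $C_1$ be a common upper bound for $2\pi|\psi_i'|$. The minimum of $\mathcal H_\alpha(\cdot,a_i^2)$ over an interval of length $C_1/q_i$ depends continuously on the interval, and it takes both signs for large $N$. So there is such an interval $J_i$ with
$$0\le\mathcal H_\alpha(v,a_i^2)\le C/q_i\qquad(v\in J_i).\tag{17}$$
The upper boundary of $A_i$ over $J_i$ contains the image under $\psi_i$ of a segment of length $2\pi/q_i$. Let $\gamma_i$ be the corresponding arc.

*Step 4: separation.* Let $v\in J_i$ and $j\in(I\cup\{\infty\})\setminus\{i\}$. By (16) and Taylor's formula,
$$\mathcal H(v,a_j^2)-\mathcal H(v,a_i^2)\le\mathcal H_\alpha(v,a_i^2)\,(a_j^2-a_i^2)-c\,d_{ij}.$$
For $j>i$, the first term on the right is at most $0$ by (17). For $j<i$, we have $a_j-a_i\ge q_i^{-1/2}$ by (13). That term is then at most
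$$C\,a_j(a_j-a_i)/q_i\le C\,q_i^{-1/2}d_{ij}=o(1)\,d_{ij}.$$
By (14), passing from the model to the true boundaries costs only $o(1)\,d_{ij}$. Hence the upper part of $\gamma_i$ lies at least $c\,d_{ij}$ above $A_j$.

The boundaries are uniformly Lipschitz graphs, so $\operatorname{dist}(\gamma_i,A_j)\ge c\,d_{ij}$. Together with (13), this proves the lemma. ∎

### 4.2 The iteration

As in [11], one step first changes the table to remove the resonant part of the defect, and then changes the charts to remove the rest. Theorem 5 lets us do the first part for all caustics at once.

**Lemma 17.** *Let $N$ be large, and consider a configuration of width $s$. Let $0<\theta\le a_N$ and $\sigma>0$ satisfy $\sigma^{K+1}\ge\theta$ and $s-3\sigma\ge s_0/2$. Suppose that*
$$a_i\ge\theta^{3/2}\quad\text{and}\quad\|\mathcal E_{a_i}(h,\varphi_i)\|_{y_i}\le\theta^m\qquad\text{for all }i\in I.$$
*Then there are a table $\tilde h$ with Lazutkin chart $\tilde\Psi$ on $\Sigma_{s-3\sigma}$ and charts $\tilde\varphi_i$ on $\Sigma_{y_i-3\sigma}$ with the following properties. The union $\tilde D$ of the new regions lies in $D$, and $\tilde h$ is holomorphic on $\tilde D$. Each of*
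$$\|\tilde h-h\|_{\tilde D,K},\quad\|\tilde\Psi-\Psi\|_{s-3\sigma,K},\quad\|\tilde\varphi_i-\varphi_i\|_{y_i-3\sigma,r+1},\quad\|\Phi_{a_i}[\tilde\Psi]-\Phi_{a_i}[\Psi]\|_{s-3\sigma,r+1}$$
*is at most $\theta^{m-L}$, and*
$$\|\mathcal E_{a_i}(\tilde h,\tilde\varphi_i)\|_{y_i-3\sigma}\le\theta^{2(m-L)}.$$

*Proof.* Assumption 12 gives $q_i\le(\pi/a_i)^{1/\varepsilon}\le Q:=\theta^{-2/\varepsilon}$. Put $e=\theta^{m-1}Q^\lambda$. By the definition of $L$,
$$Q^3e/\theta=\theta^{m-L+1}.\tag{18}$$
In particular, $Q^3e=o(1)\,\sigma$.

*The table.* By Lemma 8b), (1) and $a_iq_i\ge1$, we have $\|\mathfrak p_ih\|_{y_i}\le C\theta^m$. For large $N$, we also have $\sum_{i\ge N}1/q_i\le c_*$. Lemma 16 and Theorem 5 therefore give $f$ with
$$\mathfrak p_if=-\mathfrak p_ih\qquad\text{for all }i\in I.$$
Let $D'$ be the union of the regions of the configuration restricted to width $s-\sigma$. No arc meets the interior of any $A_j$, including $A_\infty$. So $D'$ has distance at least $c\sigma$ from the arcs, and (5) gives
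$$\|f\|_{D',K}\le C\sigma^{-K-1}Q^\lambda\theta^m\le Ce.\tag{19}$$
Put $\tilde h=h+f$ and $G_i=\mathcal E_{a_i}(\tilde h,\varphi_i)$. By linearity, $\|G_i\|_{y_i-\sigma}\le Ce$. The projections do not depend on the table, so Lemma 8b) gives $\Pi_{q_i}[\varphi_i'G_i]=0$.

*The charts.* Let $B_i$ be formed from $\tilde h$ and $\varphi_i$. By (9), (12) and (19), we have $B_i/a_i=C_{h_0}/2+o(1)$. Lemma 9 gives $\zeta_i$ with
$$\nabla(B_i\nabla\zeta_i)=-\varphi_i'G_i,\qquad\|\zeta_i\|_{y_i-\sigma}\le CQ^3e.$$
Put $\tilde\varphi_i=\varphi_i+\varphi_i'\zeta_i$. Cauchy's estimate gives $\|\tilde\varphi_i-\varphi_i\|_{y_i-2\sigma,r+1}\le CQ^3e/\theta$.

For $t\in\Sigma_{y_i-2\sigma}$, the segment from $\psi_i(t)$ to $\tilde\psi_i(t)$ has length $o(1)\,\sigma$, so it lies in $D'$. Taylor's formula and Lemma 8c) yield
$$\mathcal E_{a_i}(\tilde h,\tilde\varphi_i)=\zeta_iG_i'+O\big(\|\zeta_i\|_{y_i-\sigma}^2\big)=O\big((Q^3e/\theta)^2\big)\qquad\text{on }\Sigma_{y_i-2\sigma}.$$

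*The Lazutkin chart.* Let $\tilde\xi$ be the Lazutkin coordinate of $\tilde h$. By (19), the map $\chi=\tilde\xi\circ\Psi$ differs from the identity by a periodic function of size $O(e)$ on $\Sigma_{s-\sigma}$. By Rouché's theorem, it has a holomorphic inverse branch $\Sigma_{s-2\sigma}\to\Sigma_{s-\sigma}$ that is $O(e)$-close to the identity.

Thus $\tilde\Psi=\Psi\circ\chi^{-1}$ maps $\Sigma_{s-2\sigma}$ into $D'$, and Cauchy's estimate gives $\|\tilde\Psi-\Psi\|_{s-3\sigma,K}\le Ce/\theta$. Lemma 10b) gives the same bound for the change of $\Phi_{a_i}$.

We have shown $\tilde D\subset D'$. All the asserted estimates now follow from (18), whose spare factor $\theta$ absorbs the constants. ∎

**Proof of Theorem 13.** Define
$$\theta_0=a_N,\qquad\theta_{k+1}=\theta_k^{3/2},\qquad\sigma_k=2^{-k-4}s_0,\qquad s_{k+1}=s_k-4\sigma_k,$$
and let $I_k=\{i\ge N:a_i>\theta_k\}$. The sets $I_k$ are finite and exhaust all indices $i\ge N$. The widths $s_k$ decrease to $s_0/2$. For large $N$, we have $\sigma_k^{K+1}\ge\theta_k$ and $\theta_k=o(1)\,\sigma_k$ for all $k$.

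We construct configurations of width $s_k$, with table $h_k$ and index set $I_k$, whose defects are at most $\theta_k^m$. Since $I_0$ is empty, $h_0$ provides the first one.

Given the configuration at stage $k$, restrict it to width $s_k-\sigma_k$. For each $i\in I_{k+1}\setminus I_k$, add the chart $\varphi_i=\Phi_{a_i}[\Psi_k]$. For these indices, $\psi_i=\Psi_k+O(\theta_k^2)$. Their regions therefore lie in $\Psi_k(\Sigma_{s_k})$, and we again have a configuration. By Lemma 10a), the new defects are at most $C\theta_k^{m+1}\le\theta_k^m$.

Apply Lemma 17 with $\theta=\theta_k$ and $\sigma=\sigma_k$. The result has width $s_{k+1}$. Since $m\ge4L$, its defects are at most $\theta_k^{2(m-L)}\le\theta_{k+1}^m$.

We must check that (12) persists. The changes of the table and of its Lazutkin chart add up to at most $2\theta_0^{m-L}\le a_N$. If the index $i$ entered at stage $l$, then $\varphi_i-\Phi_{a_i}[\Psi]$ was zero at that time. Its norm therefore remains at most
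$$4\theta_l^{m-L}\le\theta_l^{3/\varepsilon}\le a_i^{2/\varepsilon}.$$
This completes the induction.

For large $N$, every region $\Psi_k(\Sigma_{s_k})$ contains $\Psi_0(\Sigma_{s_0/4})$, which contains a strip $\Sigma_{s_*}$ depending only on $h_0$. Taking $s_*$ slightly smaller, the tables $h_k$ converge near $\Sigma_{s_*}$ to a table $h$ with
$$\|h-h_0\|_{s_*}\le2a_N^{m-L}\le\omega_N^M.$$
For each $i\ge N$, the charts converge on $\Sigma_{s_0/4}$ to a chart $\varphi_i$ with $\mathcal E_{a_i}(h,\varphi_i)=0$.

It remains to verify (8). On $\mathbb R$, the functions $\varphi_i'$ are uniformly bounded in $C^2$ and bounded away from zero. Hence $\delta_i=O(a_i)$ in $C^2$. Since $\psi_i(t-a_i)=\varphi_i(t)-\delta_i(t-a_i)$, the function $h_c$ in (8) differs from $h$ by $O(a_i)$ in $C^2$. For large $N$, condition (8) therefore holds for every $i\ge N$. ∎

The construction leaves enough freedom to address the preservation question of [9] as well.

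**Corollary 18.** *For large $N$, the table $h$ constructed above is a uniform limit on $\Sigma_{s_*}$ of tables that are not similar to $h$ and have resonant caustics of all rotation numbers $\omega_n$, $n\ge N$.*

*Proof.* Since $h_0$ is not a disk, the functions $h_0,h_0',\cos,\sin$ are linearly independent. Fix a trigonometric polynomial $u$ outside their span.

At stage $k$, let $f_u$ be the function that Theorem 5 assigns to the data $(\mathfrak p_iu)$. By (1), we have $q_i^\lambda\|\mathfrak p_iu\|_{y_i}\le Cq_i^{\lambda-r}=o(1)$. So $f_u=o(1)$ on $\mathbb R$ by (5).

At this one stage, replace $f$ in the proof of Lemma 17 by $f+\theta_k^m(u-f_u)$. The new function has the same projections and still satisfies (19). The iteration thus continues and yields a table $h^{(k)}$ with all the required caustics. These tables converge to $h$ on $\Sigma_{s_*}$ as $k\to\infty$.

In both runs, the corrections after stage $k$ add up to $O(\theta_k^{3(m-L)/2})=o(1)\,\theta_k^m$. Hence, uniformly in $k$,
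$$h^{(k)}=h+\theta_k^m\,(u+o(1))\qquad\text{on }\mathbb R.$$
Near $h$, the tables similar to $h$ form a four-dimensional manifold with tangent space $\operatorname{span}(h,h',\cos,\sin)$. For large $N$, the functions $u+o(1)$ stay a fixed distance from this space. So $h^{(k)}$ is not similar to $h$ for large $k$. ∎

## Discussion and Conclusion

Infinitely many resonant caustics do not force a table to be an ellipse, even when the table is real analytic and the number of caustics grows like a power of the period. Such tables are dense (Corollary 14). This improves the single caustic of [11] to infinitely many and answers the question in [9] on creating many simultaneously.

The argument rests on two facts. Theorem 5 inverts any number of projections whose regions protrude from one another, and formula (10) supplies this geometry for every table other than the disk. For the disk, all charts coincide, and (4) has infinitely many solutions.

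There is no conflict with the rigidity theorems cited in the introduction, since their families of rotation numbers violate Assumption 12. In particular, the assumption forces $\sum_n1/q_n<\infty$. We do not know whether it can be weakened to this summability condition, or whether the exponent $1/2$ in Corollary 14c) can be raised.

Theorem 13 also omits a finite initial part of the sequence, whose length depends on the table. It therefore makes no assertion about caustics of small period.
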